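\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\Goo{G_{\infty}}
\def\Koo{K_{\infty}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\G{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\OL{\mathcal{O}}
\def\g{\mathfrak{g}}
\def\kk{\mathfrak{k}}
\def\p{\mathfrak{p}}
\def\m{\mathfrak{m}}
\def\La{\Lambda}
\def\eps{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
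\numberwithin{equation}{section}

\title{Simultaneous Savings in Weight and Level for Multiplicities of
Unitary Representations of Cohomological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\pi$ be a unitary representation of cohomological type of a semisimple
real Lie group $\Goo$, and suppose that $\pi$ is not in the discrete series.
Calegari and Emerton~\cite{CE} showed that, in a $p$-adic congruence tower,
the cuspidal multiplicity of $\pi$ is smaller than the volume by a power.
In this note we let $\pi$ vary together with the level. We show, for every
semisimple group and every prime $p$, that a power of the weight of $\pi$
can be saved \emph{in addition to} their full saving in the level.

Write $\Goo=\G(\R)$, where $\G\subseteq\GL_N$ is a connected semisimple group
over $\Q$ of dimension $d$. Groups over number fields are included by
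restriction of scalars. Let $\Koo\subseteq\Goo$ be maximal compact, and let
$\Gamma\subseteq\G(\Q)$ be arithmetic. After passing to a subgroup of finite
index we assume that $\Gamma\subseteq\GL_N(\Z)\cap\Goo^{\circ}$. We denote by
$\Gamma(p^k)$ the kernel of reduction modulo $p^k$, by $V(p^k)$ its covolume,
and by $m(\pi,\Gamma')$ the multiplicity of $\pi$ in
$L^2_{\mathrm{cusp}}(\Gamma'\backslash\Goo)$. The degrees $n$ treated in
\cite{CE} are those for which
\begin{equation}
\label{eqn:degree}
\Goo\text{ has no discrete series,}\quad\text{or}\quad
n\neq\tfrac12\dim(\Goo/\Koo).
\end{equation}

Let $W$ be an irreducible algebraic representation of $\G_{\C}$ with highest
weight $\lambda$. For each simple root $\alpha_i$ put
$\lambda_i=\langle\lambda+\rho,\alpha_i^\vee\rangle\geq1$. Let $r$ be the
largest rank of a simple factor of $\G_\C$, and define
$$\lambda_{\min}=\min_i\lambda_i,\qquad
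\|\lambda\|=\min_{S}\max_{\alpha_i\in S}\lambda_i,\qquad
c(W)=\max\bigl(\lambda_{\min}^{1/2},\ \|\lambda\|^{1/(4r)}\bigr),$$
where $S$ runs over the connected components of the Dynkin diagram.
Finally, fix a prime $p$, and let $\nu$ be the degree of a finite extension
of $\Q_p$ that splits $\G$. One can take $\nu=1$ for a set of primes of
positive density.

\begin{theorem}
\label{thm:main}
Let $\pi$ be an irreducible unitary representation of $\Goo$ such that
$H^n(\g_\infty,\kk_\infty;\pi\otimes W)\neq0$ for some $n$
satisfying~\eqref{eqn:degree}. Then for all $k\geq0$ and $\eps>0$,
$$m(\pi,\Gamma(p^k))\ll V(p^k)^{1-1/d}\cdot\dim W\cdot c(W)^{-1/\nu+\eps}.$$
The implied constant depends on $\Gamma$, $p$ and $\eps$, but not on
$k$, $\pi$ or $W$.
\end{theorem}

\begin{theorem}
\label{thm:coh}
There are constants $k_0$ and $\beta_n$, independent of $W$, such that for
all $n\geq0$, $k\geq k_0$ and $\eps>0$,
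$$\frac{\dim H^n(\Gamma(p^k),W)}{\dim W}
=\beta_nV(p^k)+O_{\Gamma,p,\eps}\bigl(V(p^k)^{1-1/d}\,c(W)^{-1/\nu+\eps}\bigr).$$
If $n$ satisfies~\eqref{eqn:degree}, then $\beta_n=0$ and the estimate holds
for all $k\geq0$.
\end{theorem}

The trivial bound for the multiplicity is $V(p^k)\dim W$. Suppose that
$\nu=1$ and that the ratios $\lambda_i/\lambda_j$ stay bounded. There are
fewer than $d/2$ positive roots, so Weyl's dimension formula and
Theorem~\ref{thm:main} give
$$m(\pi,\Gamma(p^k))\ll\bigl(V(p^k)\dim W\bigr)^{1-1/d}.$$
In this range, then, the exponent of Calegari and Emerton applies to the
whole of the trivial bound.

For fixed $W$, the same method gives an additional saving when one passes
from a principal congruence subgroup to a non-principal one inside it.

\begin{theorem}
\label{thm:sub}
Suppose that $\Goo$ is not compact and that
$\G=\mathrm{Res}_{F/\Q}\bH$, with $\bH$ absolutely almost simple of absolute
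rank $r$. Let $\p\mid p$ be a prime of $F$ with ramification index $e$, and
define $\Gamma(\p^k)$ by means of a faithful $F$-representation of $\bH$.
Fix $W$, and fix $n$ satisfying~\eqref{eqn:degree}. If $k,j\geq0$ and
$\Gamma'\subseteq\Gamma(\p^k)$ contains some $\Gamma(\p^m)$ but does not
contain $\Gamma(\p^{k+j})$, then
$$\dim H^n(\Gamma',W)\ll_{\Gamma,\p,W}[\Gamma:\Gamma']\cdot p^{-k/e}\cdot p^{-j/(4re)}.$$
The same bound holds for $m(\pi,\Gamma')$, with $\pi$ as in
Theorem~\ref{thm:main}.
\end{theorem}

We now compare these statements with earlier results, and then outline the
proof.

The main theorem of \cite{CE} is the bound
$m(\pi,\Gamma(\p^k))\ll V(\p^k)^{1-1/d}$ for fixed~$\pi$. Bergeron, Linnell,
L\"uck and Sauer~\cite{BLLS} proved the corresponding estimate for the Betti
numbers of any $p$-adic analytic tower. Both arguments rest on a theorem of
Harris~\cite{Harris} about coinvariants of Iwasawa modules.

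Power savings in the weight, at a fixed level, were first obtained by
Marshall~\cite{Ma1}. For $\GL_2$ over a field that is not totally real, and
parallel weight $w$, he saves $w^{1/3-\eps}$. Hu~\cite{Hu} raised the
exponent to $1/2-\eps$, using the mod $p$ representation theory of
$\GL_2(\Q_p)$. Fu~\cite{Fu} raised it to $1$, which is sharp for imaginary
quadratic fields. For $\GL_3/\Q$, Marshall~\cite{Ma2} saves
$w^{4/27-\eps}$, and he explains there why his argument stops at that group.
The constants in these theorems depend on the level in an unspecified way.
Even uniform versions would only let one take the better of the two savings,
whereas Theorem~\ref{thm:main} multiplies them. Kernels of Iwasawa operators
have also been used recently by Zehavi~\cite{Ze}, in Galois cohomology.

Our results have definite limits. For a fixed $\pi$ and principal levels we
do not improve the exponent $1-1/d$, and our constants still depend on $p$.
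Over a number field, Theorem~\ref{thm:main} requires the level to grow at all
the primes above $p$ together. Moreover, one would like to save the first
power of the weight, and we have not been able to do so. For $\SL_2$ at a
fixed level, Fu's bound is therefore stronger than ours.

\medskip

We take two ideas from Marshall~\cite{Ma1,Ma2}. One is to choose a lattice in
$W$ whose reduction embeds in a permutation module $\F[G/K]$. The other is to
exploit the fact that all conjugates of $K$ give the same module. The new
step is to replace an element of the non-commutative Iwasawa algebra by a
single \emph{commutative} power series $\Phi$, constructed as a determinant.
A large kernel on $\F[G/K]$ forces $\Phi$ to vanish to high order along a
whole coadjoint orbit, and a zero estimate shows that it cannot. The zero
estimate is homogeneous under scaling by $p$, which is why the two savings
multiply. We pass from kernels to cohomology as in \cite{BLLS}.

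\section{A Zero Estimate}
\label{sec:zero}

Let $E/\Q_p$ be a finite extension, with ring of integers $\OL$, uniformizer
$\varpi$ and residue field $\F$. Let $\bH$ be a connected semisimple group
over $E$ with Lie algebra $\g$, and put $D=\dim_{\Q_p}\g$. Fix an
$\OL$-lattice $\g_0\subset\g$ with $[\g_0,\g_0]\subseteq p^2\g_0$, small
enough that $\exp$ maps it bijectively onto an open subgroup $G$ of $\bH(E)$.
Then $G$ is a uniform pro-$p$ group. Write $G_k=\exp(p^k\g_0)$.

We pair $\g$ with itself by $(x,y)=\mathrm{Tr}_{E/\Q_p}\kappa(x,y)$, where
$\kappa$ is the Killing form. Unless otherwise stated, lattices are full
$\Z_p$-lattices. The dual of a lattice $L$ is written $L^\vee$, and
$L_0=\g_0^\vee$. We write the adjoint action as $g\xi$.

For a lattice $\kk$, the completed group ring $R_\kk=\F_p[[\kk]]$ of its
additive group is a power series ring in $D$ variables. Let $\ord_\kk$ be the
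order of vanishing at its maximal ideal. Throughout this section we fix a
non-zero $\Phi\in R_{\g_0}$. Since Frobenius maps $R_\kk$ isomorphically onto
$R_{p\kk}$, we may define, for any lattice $L$,
$$v(L)=p^{-m}\ord_{L^\vee}(\Phi^{p^m}),$$
where $m$ is any integer with $\Phi^{p^m}\in R_{L^\vee}$. Local homomorphisms
do not decrease orders of vanishing. Hence
\begin{equation}
\label{eqn:v}
v(L')\leq v(L)\ \text{ if }L\subseteq L',\qquad\qquad v(p^{-1}L)=p^{-1}v(L).
\end{equation}

We use the Schwartz--Zippel lemma with multiplicities~\cite{DKSS}: a non-zero
polynomial $f\in\F_p[z_1,\dots,z_D]$ satisfies
\begin{equation}
\label{eqn:sz}
\sum_{c\in\F_p^D}\mult_cf\leq p^{D-1}\deg f.
\end{equation}
The next lemma applies this once for each $p$-adic digit. The substitution in
its proof is familiar from Chai's rigidity theorem~\cite{Chai} and Arsovski's
work on $p$-adic Kakeya sets~\cite{Ar}.

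\begin{lemma}
\label{lem:average}
Let $L$ be a lattice, with Haar measure of total mass one. For $l\geq0$,
$$\int_Lv(p^lL+\Z_p\xi)\,d\xi\leq(1+l)\,v(L).$$
\end{lemma}

\begin{proof}
Replacing $\Phi$ by some $\Phi^{p^m}$, we may assume that
$\Phi\in R_{L^\vee}$. Choose dual bases of $L$ and $L^\vee$, so that
$L=\Z_p^D$ and $R_{L^\vee}=\F_p[[T_1,\dots,T_D]]$. For $\xi\in L$, let
$\Phi_\xi\in\F_p[[t,z_1,\dots,z_D]]$ be the image of $\Phi$ under
$$1+T_h\longmapsto(1+t)^{\xi_h}(1+z_h).$$
For real $x\geq1$, let $\Psi_\xi(x)$ be the minimum of $a+x|\beta|$ over the
monomials $t^az^\beta$ occurring in $\Phi_\xi$. This function is concave and
piecewise linear. Setting $t=0$ shows that $\Psi_\xi(1)=v(L)$.

The substitution extends to a local homomorphism
$$R_{(p^lL+\Z_p\xi)^\vee}\longrightarrow\F_p[[t,z_1^{1/p^l},\dots,z_D^{1/p^l}]],
\qquad[y]\longmapsto(1+t)^{(\xi,y)}\prod_h(1+z_h^{1/p^l})^{p^ly_h}.$$
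Consequently $v(p^lL+\Z_p\xi)\leq\Psi_\xi(p^l)$.

For $i\geq0$, collect the terms of $\Phi_\xi$ that attain the minimum at
$x=p^i$, and set $t=1$. This gives a non-zero polynomial $f_{\xi,i}(z)$. The
right slope of $\Psi_\xi$ at $p^i$ is $\mu_i(\xi):=\mult_0f_{\xi,i}$, and for
$i\geq1$ the left slope is $\deg f_{\xi,i}$. By concavity,
$\deg f_{\xi,i}\leq\mu_{i-1}(\xi)$. This also holds for $i=0$ if we put
$\mu_{-1}=v(L)$.

Replacing $\xi$ by $\xi+p^ic$, with $c\in\Z_p^D$, amounts to the substitution
$$z_h\longmapsto(1+t^{p^i})^{c_h}(1+z_h)-1=z_h+\bar c_ht^{p^i}+\cdots.$$
If $t$ has weight $1$ and $z_h$ has weight $p^i$, the omitted terms have
weight at least $2p^i$. Thus $f_{\xi+p^ic,i}(z)=f_{\xi,i}(z+\bar c)$. In
particular $\mu_i$ is locally constant. Averaging first over $c$,
using~\eqref{eqn:sz}, and then over $\xi$, we obtain
$\int\mu_i\leq p^{-1}\int\mu_{i-1}$. Therefore
$\int\mu_i\leq p^{-i-1}v(L)$. The lemma follows on integrating
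\[\Psi_\xi(p^l)\leq\Psi_\xi(1)+\sum_{i=0}^{l-1}(p^{i+1}-p^i)\mu_i(\xi).\qedhere\]
\end{proof}

For $A\geq0$, put
$$\Sigma(A)=\{\xi\in\g:\ v(L_0+\Z_p\xi)\geq A\}.$$
By~\eqref{eqn:v}, this set is stable under multiplication by $\Z_p$ and under
translation by $L_0$. Suppose that $L_0\subseteq L\subseteq p^{-l}L_0$, and
that $\Sigma(A)$ contains a proportion at least $\theta$ of $L$. Since
$p^lL\subseteq L_0$, Lemma~\ref{lem:average} and~\eqref{eqn:v} give
\begin{equation}
\label{eqn:fill}
v(L)\geq\frac{\theta A}{1+l},\qquad\text{and hence}\qquad
L\subseteq\Sigma\Bigl(\frac{\theta A}{1+l}\Bigr).
\end{equation}
This will let us pass from an orbit inside $\Sigma(A)$ to its tangent spaces.

For an irreducible closed subvariety $Y$ of $\g_{\overline E}$, let $\Tan Y$
be the Zariski closure of the union of the tangent spaces at its smooth
points. Here tangent spaces are regarded as \emph{linear} subspaces of
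$\g_{\overline E}$. If $X$ is smooth and irreducible and $y:X\to Y$ is
dominant, then generic smoothness shows that $dy:TX\to\g_{\overline E}$ has
dense image in $\Tan Y$. We say that $\xi$ is \emph{$s$-filling} if
$\Tan^s(\overline{\bH\xi})=\g_{\overline E}$. Equivalently, the $s$-th
iterated differential $T^s\bH\to\g_{\overline E}$ of the orbit map is
submersive at some point.

\begin{lemma}
\label{lem:filling}
\emph{(i)} A regular nilpotent element is $1$-filling.

\emph{(ii)} Suppose that the simple factors of $\g_{\overline E}$ have rank at
most $r$, and that $2^s\geq2r$. Then every $\xi$ with non-zero component in
each simple factor is $s$-filling.
\end{lemma}

\begin{proof}
We work over $\overline E$, with a Cartan subalgebra $\mathfrak t$ and a
Chevalley basis. A closed $\bH$-stable subset containing $\mathfrak t$ is all
of $\g$. For $\xi=\sum_ie_{\alpha_i}$ the tangent space $[\g,\xi]$ contains
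every simple coroot, which proves (i).

For (ii) we may assume that $\g$ is simple. The iterated differential of the
orbit map is linear in $\xi$, so the elements that are not $s$-filling form a
closed $\bH$-stable cone. If this cone were non-zero, Borel's fixed point
theorem would show that it contains the highest root vector $e_\vartheta$.
It therefore suffices to treat the cone $Y=\overline{\bH e_\vartheta}$.

Write $mY$ for the closure of the set of sums of $m$ points of $Y$.
Differentiating the addition map gives Terracini's lemma,
$\Tan(mY)=m\Tan Y$. We claim that $\Tan Y=2Y$ (compare \cite{KOY}).
Tangent vectors are limits of difference quotients, so $\Tan Y\subseteq2Y$.
Conversely, the conjugates of the pairs $(ae_\vartheta,be_{-\vartheta})$ with
$ab\neq0$ are dense in $Y\times Y$, by the Bruhat decomposition. For such a
pair, $ae_\vartheta+be_{-\vartheta}$ is conjugate to a multiple of the coroot
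$h_\vartheta\in[\g,e_\vartheta]$. This proves the claim.

It follows that $\Tan^sY=2^sY$. The Weyl conjugates of $h_\vartheta$ span
$\mathfrak t$, and their multiples lie in $2Y$. Hence
$2^sY\supseteq2rY\supseteq\mathfrak t$.
\end{proof}

\begin{prop}
\label{prop:zero}
Let $\Xi\subset L_0$ be a compact set of $s$-filling elements. Suppose that
$\xi\in\Xi$, that $u\geq0$ is an integer, and that
$p^{-2^su}g\xi\in\Sigma(A)$ for all $g\in G$. Then
$$A\ll(1+u)^{s+1}p^{-u}\,v(L_0).$$
The implied constant depends only on $G$, $s$ and $\Xi$; in particular it is
independent of $\Phi$.
\end{prop}

\begin{proof}
Define maps $y_i:\g_0^{2^i}\to L_0$ by
$$y_0(\omega)=\exp(\ad\omega)\xi,\qquad
y_{i+1}(\omega,\omega')=dy_i(\omega)\,\omega'.$$
Since $[\g_0,L_0]\subseteq p^2L_0$, each $y_i$ is a power series whose
coefficients lie in $L_0$ and tend to zero. Put $A_i=(2+2^{s+1}u)^{-i}A$. We
claim that
\begin{equation}
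\label{eqn:induction}
p^{-2^{s-i}u}\,y_i(\g_0^{2^i})\subseteq\Sigma(A_i)\qquad(0\leq i\leq s).
\end{equation}
For $i=0$ this is the hypothesis. Assume it for some $i<s$. Put
$m=2^{s-i-1}u$, fix $\omega$, and consider the lattice
$$L=L_0+\Z_p\,p^{-2m}y_i(\omega)+p^{-m}dy_i(\omega)\g_0^{2^i}.$$
If $t\in\Z_p^\times$, Taylor's formula gives
$$tp^{-2m}y_i(\omega)+p^{-m}dy_i(\omega)\omega'
\equiv tp^{-2m}y_i(\omega+p^mt^{-1}\omega')\pmod{L_0}.$$
The right side lies in $\Sigma(A_i)$. Thus $\Sigma(A_i)$ contains a
proportion at least $1-1/p\geq1/2$ of $L$. By~\eqref{eqn:fill} we have
$L\subseteq\Sigma(A_{i+1})$, and this proves~\eqref{eqn:induction}.

The map $y_s$ is the iterated differential of the orbit map, written in a
chart on an open subset of $(T^s\bH)(E)$. That subset is Zariski dense, so
$y_s$ is submersive at some $\omega$. The image of $dy_s(\omega)$ then
contains $p^bL_0$ for some $b$, and the same $\omega$ and $b$ work for all
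nearby $\xi$. By compactness, $b$ may be chosen independently of $\xi\in\Xi$.
By Hensel's lemma, the image of $y_s$ contains $y_s(\omega)+p^{2b+1}L_0$.
Hence $\Sigma(A_s)$ contains a proportion at least $p^{-(2b+1)D}$ of
$p^{-u}L_0$. Now~\eqref{eqn:v} and~\eqref{eqn:fill} give
$p^{-u}v(L_0)=v(p^{-u}L_0)\gg A_s/(1+u)$.
\end{proof}

\section{Iwasawa Theory}
\label{sec:iwasawa}

We keep the notation of Section~\ref{sec:zero}, and recall some facts from
\cite[Ch.~3, 4, 7, 9]{DDMS}. Every open subgroup of $G$ contains a uniform
open subgroup whose index in it is bounded in terms of $p$ and $D$. The
uniform open subgroups of $G$ are the groups $K=\exp\kk$, where
$\kk\subseteq\g_0$ is a lattice with $[\kk,\kk]\subseteq2p\kk$, and one has
$[G:K]=[\g_0:\kk]$. Write $\Omega_K=\F_p[[K]]$, with maximal ideal $\m_K$.
If $x_1,\dots,x_D$ is a basis of $\kk$, then the $\exp x_i$ generate $K$
topologically. By a theorem of Lazard, the $\m_K$-adic graded ring of
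$\Omega_K$ is the polynomial ring on the symbols of the elements
$\exp(x_i)-1$. Finally, $\La=\Z_p[[G]]$ is a Noetherian domain, and so has a
division ring of fractions.

Fix a non-zero $a\in\Omega_G$. Let $f$ be its symbol, a homogeneous
polynomial of degree $\delta$, and let $M$ be the right module
$\Omega_G/a\Omega_G$. For an open subgroup $K$, the space of coinvariants
$M_K$ is the cokernel of $a$ on $\F_p[G/K]$. Hence
$$\dim\ker\bigl(a\mid\F_p[G/K]\bigr)=\dim M_K,$$
and this number is unchanged when $K$ is conjugated in $G$.

\begin{prop}
\label{prop:linear}
Let $K=\exp\kk$ be a uniform open subgroup of $G$, and suppose that
$\delta>0$. There is a non-zero $\Phi\in R_{\g_0}$, depending on $a$ and $K$,
for which $v(L_0)>0$ and
$$\frac{\dim M_K}{[G:K]}\leq(D-1)!\,\delta\cdot\frac{v(g\kk^\vee)}{v(L_0)}
\qquad\text{for all }g\in G.$$
\end{prop}

\begin{proof}
Choose $q=p^l$ with $q\g_0\subseteq\kk$, and put $K^q=\exp(q\kk)$.

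We first compare $K$ with $K^q$. As $\Omega_G$ is free over $\Omega_K$, the
$\Omega_K$-module $M$ is the cokernel of a square matrix. After splitting off
an invertible block, we may take this matrix to have size $m=\dim M_K$ and
entries in $\m_K$. The endomorphism that it induces on $(\Omega_K/\m_K^q)^m$
kills $(\m_K^{q-1}/\m_K^q)^m$. Its cokernel $M/M\m_K^q$ therefore has
dimension at least $m\binom{q+D-2}{D-1}$. Since $K^q\subseteq1+\m_K^q$, we
obtain
\begin{equation}
\label{eqn:scale}
\dim M_K\leq(D-1)!\,q^{1-D}\dim M_{K^q}.
\end{equation}
All the conjugates of $K^q$ lie between $G_{2l}$ and $G_l$. This is useful
because $x\mapsto\exp(qx)$ induces an isomorphism of \emph{abelian} groups
$\g_0/q\g_0\simeq G_l/G_{2l}$.

We next construct $\Phi$. Let $x_1,\dots,x_D$ be a basis of $\g_0$. Put
$b_i=\exp(x_i)-1$, with symbol $X_i$, and write
$b^\alpha=b_1^{\alpha_1}\cdots b_D^{\alpha_D}$. Since $b_i^q=\exp(qx_i)-1$,
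the monomials $b^{q\gamma}$ form a topological basis of $\Omega_{G_l}$. The
products $b^\alpha b^{q\gamma}$ with $0\leq\alpha_i<q$ have symbols
$X^{\alpha+q\gamma}$, and so form a topological basis of $\Omega_G$. For
$0\leq\beta_i<q$, write
$$ab^\beta=\sum_{\alpha,\gamma}c_{\alpha\beta\gamma}\,b^\alpha b^{q\gamma},
\qquad
B_{\alpha\beta}=\sum_\gamma c_{\alpha\beta\gamma}T^\gamma\in R_{\g_0},$$
where $T_i=[x_i]-1$. Then $B$ is a square matrix of size $q^D$. We set
$\Phi=\det B$.

The coefficient $c_{\alpha\beta\gamma}$ vanishes unless
$q|\gamma|\geq\delta+|\beta|-|\alpha|$. The terms for which equality holds
form the matrix $B^0$ of multiplication by $f$ on $\F_p[X]$, regarded as a
free module over $\F_p[T]$ with $T_i=X_i^q$. On expanding the determinant, we
see that every term of $\Phi$ has degree at least $\delta q^{D-1}$, and that
the part of exactly this degree is $\det B^0$. Multiplication by $f$ is
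injective, so $\det B^0\neq0$. Thus
\begin{equation}
\label{eqn:order}
v(L_0)=\ord_{\g_0}\Phi=\delta q^{D-1}.
\end{equation}

Now let $g\in G$. By construction, $M_{gK^qg^{-1}}$ is the cokernel of the
reduction of $B$ to $\F_p[\g_0/g\kk]$. The ring $R_{\g_0}$ is free of rank
$[G:K]$ over $R_{g\kk}$, and the extension is purely inseparable. Regarded as
an $R_{g\kk}$-linear map, $B$ therefore has determinant
$\mathrm{Norm}(\Phi)=\Phi^{[G:K]}$. The corank of a square matrix modulo the
maximal ideal is at most the order of its determinant. Hence
$$\dim M_{K^q}=\dim M_{gK^qg^{-1}}\leq\ord_{g\kk}\bigl(\Phi^{[G:K]}\bigr)
=[G:K]\,v(g\kk^\vee).$$
Combining this with~\eqref{eqn:scale} and~\eqref{eqn:order} proves the
proposition.
\end{proof}

The case $K=G_k$, $j=0$ of the next theorem is the estimate of
Harris~\cite{Harris} for the module $M$.

\begin{theorem}
\label{thm:modp}
Let $\Xi\subset L_0$ be a compact set of $s$-filling elements, and let
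$k,j\geq0$. Let $K\subseteq G_k$ be an open subgroup such that
$(\xi,\log K)\subseteq p^{k+j}\Z_p$ for some $\xi\in\Xi$. Then
$$\dim\ker\bigl(a\mid\F_p[G/K]\bigr)\ll[G:K]\cdot p^{-k}\cdot(1+j)^{s+1}p^{-j/2^s},$$
with a constant depending only on $a$, $G$, $s$ and $\Xi$.
\end{theorem}

\begin{proof}
If $\delta=0$, then $a$ is a unit and the kernel is zero. So assume that
$\delta>0$. Passing to a subgroup of bounded index in $K$ preserves the
hypotheses and does not decrease $\dim M_K$. We may thus take $K=\exp\kk$ to
be uniform. Let $\Phi$ be given by Proposition~\ref{prop:linear}. The
hypotheses say that $\kk^\vee\supseteq p^{-k}(L_0+\Z_pp^{-j}\xi)$.
By~\eqref{eqn:v},
$$v(g\kk^\vee)\leq p^{-k}\,v(L_0+\Z_pp^{-j}g\xi).$$
Hence $p^{-j}g\xi\in\Sigma(A)$ for all $g\in G$, where
$$A=\frac{p^k\,v(L_0)}{(D-1)!\,\delta}\cdot\frac{\dim M_K}{[G:K]}.$$
Apply Proposition~\ref{prop:zero} with $u=\lfloor j/2^s\rfloor$, and cancel
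$v(L_0)$.
\end{proof}

For the rest of this section, suppose that $\bH$ is split, and put
$\nu=[E:\Q_p]$. Choose a Chevalley basis, with Borel subalgebra
$\mathfrak b$. Take $\g_0$ to be $p^c$ times its $\OL$-span, with $c\geq2$
sufficiently large. The basis vectors then lie in $L_0$.

Let $W$ be an irreducible algebraic representation of $\bH$ over $E$. It is
convenient here to let $\lambda$ denote the highest weight of the dual $W^*$;
this does not change $\lambda_{\min}$, $\|\lambda\|$ or $c(W)$. Let $h$ exceed
the height of every coroot, and let $j_i$ be the least integer with
$p^{\nu j_i}\geq h\lambda_i$. For a positive root $\alpha$, let $j_\alpha$ be
the largest $j_i$ such that $\alpha_i$ occurs in $\alpha$. Then
\begin{equation}
\label{eqn:jalpha}
\langle\lambda,\alpha^\vee\rangle<p^{\nu j_\alpha}
\leq p^\nu h\,\langle\lambda+\rho,\alpha^\vee\rangle.
\end{equation}
Define
$$\kk_\lambda=(\mathfrak b\cap\g_0)\oplus\bigoplus_{\alpha>0}p^{c+j_\alpha}\OL e_{-\alpha}.$$
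This equals $\sum_{t\geq0}p^t(\mathfrak q_t\cap\g_0)$, where $\mathfrak q_t$
is the standard parabolic subalgebra whose Levi factor has simple roots
$\{\alpha_i:j_i\leq t\}$. The $\mathfrak q_t$ increase with $t$, so
$[\kk_\lambda,\kk_\lambda]\subseteq p^2\kk_\lambda$.

The following lemma extends Marshall's choice of lattice
in~\cite{Ma1,Ma2}.

\begin{lemma}
\label{lem:lattice}
Let $k\geq0$ and $K=\exp(p^k\kk_\lambda)$. Then $[G_k:K]\ll\dim W$, uniformly
in $k$ and $W$. Moreover $W$ has a $G_k$-stable $\OL$-lattice $W^\circ$ such
that $W^\circ/\varpi$ embeds in $\F[G_k/K]$.
\end{lemma}

\begin{proof}
The index is $\prod_{\alpha>0}p^{\nu j_\alpha}$, so the first claim follows
from~\eqref{eqn:jalpha} and Weyl's dimension formula.

Let $w^*\in W^*$ be a highest weight vector, and put
$f_w(g)=\langle w,gw^*\rangle$ for $w\in W$. As $G_k$ is compact and Zariski
dense, $W^\circ=\{w:f_w(G_k)\subseteq\OL\}$ is a $G_k$-stable lattice. The
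map $w\mapsto f_w\bmod\varpi$ embeds $W^\circ/\varpi$ equivariantly in the
functions $G_k\to\F$. We check that these functions are right invariant under
a set of topological generators of $K$.

The pro-$p$ group $\exp(\mathfrak b\cap p^k\g_0)$ acts on $w^*$ by a
character, which must be trivial modulo $\varpi$. For $\alpha>0$,
$w\in W^\circ$ and $g\in G_k$, consider the polynomial
$$P(t)=f_w\bigl(g\exp(tp^{k+c}e_{-\alpha})\bigr).$$
It maps $\OL$ to $\OL$, and its degree is at most
$\langle\lambda,\alpha^\vee\rangle<|\OL/p^{j_\alpha}\OL|$. We must show that
$P(t)\equiv P(0)\pmod\varpi$ for $t\in p^{j_\alpha}\OL$.

Interpolate $P$ at a set $S\ni0$ of representatives for
$\OL/p^{j_\alpha}\OL$, with Lagrange polynomials $\ell_x$ for $x\in S$. The
valuation of $\prod_{x'\neq x}(x-x')$ does not depend on $x$. For
$t\in p^{j_\alpha}\OL$ and $x\neq0$, it follows that $\ell_x(t)$ has the same
valuation as $t/x$, which is positive. Since $\sum_x\ell_x=1$, we get
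$P(t)=\sum_xP(x)\ell_x(t)\equiv P(0)$.
\end{proof}

\begin{theorem}
\label{thm:kernel}
Let $b\in\La$ be non-zero. For $k\geq0$ and an open subgroup
$K'\subseteq G_k$, put $X=W\otimes E[G/K']$. Then
$$\dim_E\ker(b\mid X)\ll_{b,G,\eps}p^{-k}\,c(W)^{-1/\nu+\eps}\dim_EX.$$
\end{theorem}

\begin{proof}
Dividing $b$ by a power of $p$, we may assume that its image $a\in\Omega_G$
is non-zero. Take $K$ and $W^\circ$ as in Lemma~\ref{lem:lattice}. Then
$\Ind_{G_k}^G(W^\circ\otimes\OL[G_k/K'])$ is a $G$-stable lattice in $X$.
Since $G_k$ is pro-$p$, the reduction of this lattice is a successive
extension of $[G_k:K']$ copies of $\Ind_{G_k}^G(W^\circ/\varpi)$, which is a
submodule of $\F[G/K]$. Hence
$$\dim_E\ker(b\mid X)\leq[G_k:K']\,\dim\ker\bigl(a\mid\F_p[G/K]\bigr).$$
Note also that $[G_k:K'][G:K]\ll[G:K']\dim W=\dim X$.

We now apply Theorem~\ref{thm:modp} twice, using Lemma~\ref{lem:filling}.
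First take $\xi=\sum_ie_{\alpha_i}$, $s=1$ and $j=\min_ij_i$. Then
$p^j\geq\lambda_{\min}^{1/\nu}$, and we obtain the factor
$p^{-k}\lambda_{\min}^{-1/(2\nu)+\eps}$.

Next let $\xi$ be the sum of the highest root vectors $e_\vartheta$ of the
simple factors, and let $j=\min_\vartheta j_\vartheta$. Choose $s$ with
$2r\leq2^s<4r$. Then $p^j\geq\|\lambda\|^{1/\nu}$, and we obtain the factor
$p^{-k}\|\lambda\|^{-1/(4r\nu)}$.

In both cases the hypothesis $(\xi,p^k\kk_\lambda)\subseteq p^{k+j}\Z_p$
holds because $e_\alpha$ is orthogonal to every basis vector other than
$e_{-\alpha}$.
\end{proof}

\section{Cohomology of Congruence Subgroups}

Consider a family of pairs $(X,\eta)$, where $X$ is a finite-dimensional
continuous representation of $G$ over $E$ and $\eta>0$. Call the family
\emph{controlled} if, for each non-zero $b\in\La$, one has
$\dim\ker(b\mid X)\ll_b\eta\dim X$ throughout the family. The next lemma is
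the reduction used in~\cite[\S2]{BLLS}.

\begin{lemma}
\label{lem:rank}
Let $\Gamma_0\subseteq G$ be a subgroup for which $\Z$ has a resolution by
finitely generated free $\Z[\Gamma_0]$-modules. Let $U$ be a
finite-dimensional $\Q$-representation of $\Gamma_0$. For each $n$ there is
an integer $r_n$ such that, in every controlled family,
$$\dim_EH^n(\Gamma_0,U\otimes X)=(r_n+O(\eta))\dim_EX.$$
\end{lemma}

\begin{proof}
The cohomology is computed by a complex of finite powers of $X$, whose
differentials are matrices over $\Q[\Gamma_0]$ that do not depend on $X$. It
thus suffices to show that a matrix $B$ over $\La$ satisfies
$\rk(B\mid X)=(t+O(\eta))\dim X$, where $t$ is its rank over the division
ring of fractions of $\La$.

Row and column reduction, followed by clearing denominators, gives square
matrices $P$ and $Q$ over $\La$ of full rank with
$$PBQ=\begin{pmatrix}bI_t&0\\0&0\end{pmatrix},\qquad b\neq0.$$
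Hence $\rk(B\mid X)\geq(t-O(\eta))\dim X$. Applied to $P$ and $Q$, this lower
bound shows that their kernels have dimension $O(\eta\dim X)$. Therefore
$\rk(B\mid X)\leq\rk(PBQ\mid X)+O(\eta\dim X)$, which gives the upper bound.
\end{proof}

Arithmetic groups have such resolutions, by Borel and Serre~\cite{BS}.

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
Let $E/\Q_p$ be an extension of degree $\nu$ that splits $\G$. Take
$\bH=\G_E$ and $G$ as in Theorem~\ref{thm:kernel}, with $c$ so large that
$G\subseteq\GL_N(\OL)$. An embedding $E\hookrightarrow\C$ identifies the
irreducible algebraic representations over the two fields, and preserves the
dimensions of their cohomology groups.

Put $K_k=\G(E)\cap(1+p^kM_N(\OL))$. There is a $k_0$ such that
$K_k\subseteq G_{k-k_0}$ for all $k\geq k_0$, and these $K_k$ are normal in
$G$. By Theorem~\ref{thm:kernel}, the pairs
$$X=W\otimes E[G/K_k],\qquad\eta=p^{-k}c(W)^{-1/\nu+\eps}$$
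form a controlled family as $W$ and $k\geq k_0$ vary.

Let $\Gamma_0=\Gamma(p^{k_0})\subseteq G$; it need not be dense. Since
$\Gamma_0\cap K_k=\Gamma(p^k)$, the restriction of $X$ to $\Gamma_0$ is a
direct sum of copies of $\Ind_{\Gamma(p^k)}^{\Gamma_0}W$. Shapiro's lemma and
Lemma~\ref{lem:rank}, with $U=\Q$, give
$$\frac{\dim H^n(\Gamma(p^k),W)}{[\Gamma_0:\Gamma(p^k)]\dim W}
=\frac{\dim H^n(\Gamma_0,X)}{\dim X}
=r_n+O\bigl(p^{-k}c(W)^{-1/\nu+\eps}\bigr).$$
As $V(p^k)\ll p^{dk}$, we have $p^{-k}\ll V(p^k)^{-1/d}$. This proves the
estimate, with $\beta_n=r_n/V(p^{k_0})$.

Taking $W$ trivial shows that
$\beta_n=\lim_k\dim H^n(\Gamma(p^k),\C)/V(p^k)$. Under~\eqref{eqn:degree} this
limit is zero, by \cite[Thm.~1.2]{CE}. The bound for $k<k_0$ then follows,
since restriction to a subgroup of finite index is injective on cohomology in
characteristic zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
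By a theorem of Borel \cite[Cor.~5.5]{Borel}, cuspidal cohomology injects into
cohomology. So if $H^n(\g_\infty,\kk_\infty;\pi\otimes W)\neq0$, then
\begin{equation}
\label{eqn:borel}
m(\pi,\Gamma')\leq[\Goo:\Goo^\circ]\,\dim H^n(\Gamma',W)
\end{equation}
for every $\Gamma'$ of finite index in $\Gamma$. Now apply
Theorem~\ref{thm:coh}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
This time take $E=F_\p$; the group $\bH$ need not split over $E$. Let
$\bH\subseteq\GL_{N'}$ be the embedding that defines the levels. By strong
approximation, the closure of $\Gamma$ in $\bH(E)$ is open. Put
$\g_0=\g\cap p^cM_{N'}(\OL)$. For $c$ large, $G_l$ is the closure of
$\Gamma(\p^{e(c+l)})$ for every $l\geq0$. Let $\Gamma_0=\Gamma(\p^{ec})$.

We are free to replace $\Gamma'$ by a subgroup of bounded index. We may
therefore assume that $\Gamma'=\Gamma_0\cap K$, with $K=\exp\kk$ uniform and
open in $G$. Then $\Gamma_0/\Gamma'=G/K$. Put
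$$k'=\max(0,\lfloor k/e\rfloor-c),\qquad
k'+j'=\max(0,\lfloor(k+j)/e\rfloor-c).$$
We have $K\subseteq G_{k'}$, and $\kk\not\supseteq p^{k'+j'}\g_0$ unless
$k'+j'=0$. In either case the theory of elementary divisors provides
$\xi\in L_0\smallsetminus pL_0$ with $(\xi,\kk)\subseteq p^{k'+j'}\Z_p$.

Choose $s$ with $2r\leq2^s<4r$. By Lemma~\ref{lem:filling}, the compact set
$L_0\smallsetminus pL_0$ consists of $s$-filling elements. By
Theorem~\ref{thm:modp} and reduction modulo $p$, the pairs
$(E[G/K],\,p^{-k'-j'/(4r)})$ and $(E[G/G_l],\,p^{-l})$ together form a
controlled family.

Let $U$ be an algebraic representation of $\G$ over $\Q$ such that $U_\C$
contains $W$, and apply Lemma~\ref{lem:rank}. Using the pairs of the second
kind and \cite[Thm.~1.2]{CE}, we find that $r_n=0$. The pairs of the first
kind then give the stated bound, because
$k'+j'/(4r)=k/e+j/(4re)+O(1)$. The bound for multiplicities follows
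from~\eqref{eqn:borel}.
\end{proof}

\begin{example}
Let $\G=\SL_3$, and let $W_w$ have highest weight $(w,0,-w)$ with $w\geq1$.
The trivial bound is $p^{8k}w^3$. For every prime $p$ and every $n$ we obtain
$$\dim H^n(\Gamma(p^k),W_w)\ll p^{7k}\,w^{5/2+\eps}.$$
For fixed $w$ this is the bound of \cite{CE}. For fixed $k$ it improves the
exponent $3-4/27$ of \cite{Ma2}.

Similarly, let $\Gamma$ be a Bianchi group, and let $p$ split in its
imaginary quadratic field. The trivial bound is now $p^{6k}w^2$, and we obtain
$$\dim H^1\bigl(\Gamma(p^k),\Sym^w\otimes\overline{\Sym^w}\bigr)
\ll p^{5k}\,w^{3/2+\eps}.$$
\end{example}

\begin{remark}
The factor $p^{-k}$ in Theorem~\ref{thm:modp} cannot be improved, as one sees
by taking $a=g-1$ and $K=G_k$. Neither can the exponent $1/2$ when $s=1$,
because a non-trivial unipotent element of $\SL_2(\Z_p)$ fixes $\gg p^{j/2}$
points of $\mathbf P^1(\Z/p^j\Z)$. A larger saving for regular weights would
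therefore need more than the permutation modules used here.
\end{remark}

\begin{question}
Can $c(W)^{-1/\nu+\eps}$ be replaced by $\|\lambda\|^{-1}$ in
Theorem~\ref{thm:main}? For Bianchi groups this asks for the bound $p^{5k}w$,
which would contain the bounds of both \cite{CE} and \cite{Fu}.
\end{question}

\end{document}
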